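\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath,amsfonts}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\C}{\mathbb{C}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\D}{\mathcal{D}}
\renewcommand{\H}{\mathcal{H}}
\renewcommand{\L}{\mathcal{L}}
\renewcommand{\O}{\mathcal{O}}
\newcommand{\R}{\mathcal{R}}
\newcommand{\cS}{\mathcal{S}}
\newcommand{\T}{\mathcal{T}}
\newcommand{\V}{\mathcal{V}}
\newcommand{\W}{\mathcal{W}}
\newcommand{\h}{\mathfrak{h}}
\newcommand{\bt}{\mathbf{t}}
\newcommand{\bg}{\mathbf{g}}
\newcommand{\bj}{\mathbf{j}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\gl}{\lambda}
\newcommand{\ga}{\alpha}
\newcommand{\pd}{\partial}
\newcommand{\wt}{\widetilde}
\DeclareMathOperator{\Disc}{Disc}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\tr}{tr}

\begin{document}
\title{$\W$-constraints for Smooth Projective Varieties}
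\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that the total descendant potential of every smooth projective variety $X$ is a highest weight vector for a vertex algebra $\W_X$, which has one free generator for each element of a basis of $H^*(X)$. The generators quantize the inverse of the period map of quantum cohomology, and the main result is that all their quantum corrections are differential polynomials. The constraints give a rule for removing an arbitrary descendant insertion. Semi-simplicity is not assumed. The proof compares $X$ with the product of $X$ and a singularity of type $A_N$.
\end{abstract}
\maketitle

\section{Introduction}

By the theorem of Witten and Kontsevich \cite{W,Ko}, the descendant integrals on the moduli space of stable curves satisfy the Virasoro constraints, and these determine them. The Virasoro conjecture \cite{EHX} extends the constraints to the total descendant potential $\D_X$ of a smooth projective variety $X$. It holds when the quantum cohomology is semi-simple \cite{G1,Te} and when $X$ is a curve \cite{OP}, and a proof for all $X$ was recently announced in \cite{LW}. However, the Virasoro operators only tell us how to remove descendants of the unit class.

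For the singularity of type $A_N$ the descendants of the other classes are removed by the $\W_{N+1}$-constraints \cite{AM}. B.~Bakalov and T.~Milanov derived these from Picard--Lefschetz periods \cite{BM1}, and later treated all simple singularities \cite{BM2}. Both papers ask whether there are rules for removing every class in Gromov--Witten theory, that is, whether $\D_X$ is a highest weight vector for a larger algebra. Their method uses Givental's formula, so it requires semi-simplicity. Even for a non-simple singularity, \cite{BM2} leaves open how the algebra should be defined in order to be larger than the Virasoro algebra.

In this article we construct such constraints for every $X$. For a simple singularity, the generators of the $\W$-algebra quantize the Weyl group invariants, which are the flat coordinates written as functions of the periods. In general the flat coordinates are not polynomials in the periods, but they can still be expanded in them. We prove that they can be quantized.

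\subsection{Formulation of the main result.}\label{formulation}
Let $X$ be a connected smooth complex projective variety of dimension $d$, and let $H=H^*(X;\C)$ with the Poincar\'e pairing $(\ ,\ )$. Fix a basis $v_0=\one,v_1,\dots$ of classes of pure Hodge type. Let $t^a$ be the corresponding coordinates and put $|a|=\frac12\deg v_a$. Odd classes are allowed. The signs they produce follow the Koszul rule and will not be written. With $Q$ the Novikov variables and $\bt(z)=\sum_{k\geq0}\bt_kz^k$,
\[
\D_X=\exp\sum_{g,n,\beta}\frac{\hbar^{g-1}Q^\beta}{n!}\langle\bt(\psi),\dots,\bt(\psi)\rangle_{g,n,\beta}.
\]
We use Givental's formalism \cite{G1}. An element of $\H=H((z^{-1}))$ is written as $\sum q_kz^k+\sum p_k(-z)^{-k-1}$, and linear functions on $\H$ are quantized by $\sum q_kz^k=\bt-z\one$ and $p_k=\hbar\,\pd/\pd q_k$. We write $\bullet$ for the quantum product, $E$ for the Euler field, and $S_t(z)$ for the calibration, so that $z\pd_aS_t=v_a\bullet S_t$. The grading operator $\mu$ acts on $H^{p,q}$ by $d/2-p$. Put
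\[
m=\begin{cases}1& \text{if $d$ is even,}\\ 2&\text{if $d$ is odd,}\end{cases}
\qquad \theta=\mu-\frac m2 .
\]
The eigenvalues of $\theta$ lie in $\frac12+\mathbb Z$. A \emph{period} is a sequence of $H$-valued functions $I^{(n)}(t)$, $n\in\mathbb Z$, such that
\begin{equation}\label{periods}
\pd_aI^{(n)}=-v_a\bullet I^{(n+1)},\qquad -E\bullet I^{(n+1)}=(\theta-n)I^{(n)}.
\end{equation}
This is the second structure connection \cite{D}. Its solutions are formal series whose coefficients involve $(-t^0)^{1/2}$ and $\log(-t^0)$. They form a free module $\h$ of rank $\dim H$ over the Novikov ring, and
\[
(\ga|\ga')=-\bigl(\theta I^{(0)}_\ga,I^{(-m)}_{\ga'}\bigr)
\]
is a constant non-degenerate pairing on $\h$. For $\bg=\sum g_kz^k\in\H$ put
\[
J_\ga(\bg;t)=\sum_k\bigl(I^{(-k)}_\ga(t),g_k\bigr),\qquad \Pi_\ga(t)=J_\ga(-z\one;t).
\]
The \emph{period map} $\Pi$ satisfies $\pd_a\Pi_\ga=J_\ga(v_a;t)$, so its Jacobian is invertible. Let $J_\ga(\gl)$ be the quantization of the linear function $\bg\mapsto J_\ga(S_0\bg;-\gl\one)$. These currents are free fields (Lemma \ref{contraction}):
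\begin{equation}\label{ope}
J_\ga(\gl)J_{\ga'}(\gl')\sim\hbar\,\frac{m!\,(\ga|\ga')}{(\gl-\gl')^{m+1}}.
\end{equation}

Let $t',t'',\dots$ be the jet variables of a curve $t(\gl)$ in $H$. Our algebra of differential polynomials is
\[
\V=\C[[t^a:|a|=1]]\,[(t^0)^{-1},t,t',t'',\dots]\,[[Q]].
\]
Let $\V_+\subset\V$ be the subalgebra without negative powers of $t^0$. Every $F\in\V$ can be regarded as a function of the $\Pi_\ga$ and their derivatives. Expand this function in a Taylor series at the line $t=-\gl\one$, substitute $J_\ga(\gl)$ for $\Pi_\ga$, and normally order each product by subtracting the poles \eqref{ope}. The result is a field $F(\gl)$. Wick's formula makes $\V[[\hbar]]$ an $\hbar$-adic vertex algebra, a localization of the free field algebra as in \cite{AKM}.

We call $F\in\V[[\hbar]]$ a \emph{constraint} if $F(\gl)\D_X$ contains no negative powers of $\gl$. As in \cite{BM1,BM2}, this says that the modes $F_{(n)}$, $n\geq0$, annihilate $\D_X$.

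\begin{theorem}\label{t1}
For every $a$ there is a unique constraint
\[
W^a=t^a+\sum_{g\geq1}\hbar^gW^a_g,\qquad W^a_g\in\V,
\]
such that the $W^a_g$ contain only negative powers of $t^0$. The differential polynomial $W^a_g$ is homogeneous of degree $(m+1)g$, where the $k$-th derivative of $t$ has degree $k$.
\end{theorem}

\subsection{The vertex algebra $\W_X$.}
Let $\W_X\subset\V[[\hbar]]$ be the set of all constraints. Let $\A_X$ be the total ancestor potential at $t=0$. It is related to $\D_X$ by $\D_X=\mathrm{const}\cdot\widehat S_0^{-1}\A_X$.

\begin{theorem}\label{t2}
The following hold for every $X$.
\begin{enumerate}
\item[a)] $\W_X$ is a vertex subalgebra, freely generated by the $W^a$. More precisely, replacing monomials in the $t^a$ and their derivatives by normally ordered monomials in the $W^a$ and their derivatives is a bijection $\V_+[[\hbar]]\to\W_X$.
\item[b)] If $d$ is even, the classical limit of $\W_X$ is $\V_+$ with the Dubrovin--Novikov bracket of the intersection form, up to sign.
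\item[c)] For every $a$ and $k$, the constraints express each ancestor correlator containing $v_a\bar\psi^k$ through correlators with smaller $2g+n$. They determine $\A_X$ and $\D_X$ up to constant factors.
\end{enumerate}
\end{theorem}

For even $d$, the coordinate $t^{\rm pt}$ of the point class is a non-zero multiple of the quadratic Sugawara element. Its modes are the Virasoro operators in the free field form of \cite{EJX,DZ}. By the uniqueness in Theorem \ref{t1}, the Virasoro conjecture then says that $W^{\rm pt}=t^{\rm pt}$. We do not use the Virasoro conjecture.

\subsection{Final remark.}
The fields $W^a(\gl)$ are in general differential operators of infinite order, and we do not give a closed formula for the $W^a_g$. They are computed from the invariants of genus at most $g$. In the semi-simple case they are determined by genus $0$, by \cite{Te}, and we do not claim this in general.

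It is a formal matter to find the $W^a_g$ if one is allowed to divide by $(t^0)'$ (Lemma \ref{rational}). The content of Theorem \ref{t1} is that these denominators cancel, so that each genus is described by finitely many functions of $t$. In this respect it resembles the polynomiality of the Dubrovin--Zhang hierarchy \cite{BPS,BLS}.

The proof uses three earlier ideas. Checking regularity at one critical value at a time comes from \cite{BM1}. Obtaining identities from the regularity of Witten's class at non-semi-simple points comes from \cite{PPZ}. The scaling argument of Section \ref{step3} was suggested by the $x$--$y$ swap of topological recursion \cite{ABDKS}.

\section{From periods to constraints}\label{sec2}

This section sets up the calculus of fields and derives Theorem \ref{t2} from Theorem \ref{t1}. The calculus will also be needed for an auxiliary family of theories, which we introduce first.

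\subsection{The theories $X\otimes A_N$.}
Let $\T$ be the space of polynomials $x^{N+1}/(N+1)+(\text{terms of degree}<N)$. It is a Frobenius manifold, whose flat coordinates are polynomials in the coefficients. Its tangent vectors are polynomials of degree $<N$. Let $H_N$ be the space of flat vector fields, and let $\Disc$ be the product of the critical values, an irreducible polynomial on $\T$.

Witten's $(N+1)$-spin class, suitably normalized and shifted to $f\in\T$, is a cohomological field theory with unit. It depends polynomially on $f$, and its Frobenius manifold is $\T$ \cite{PPZ}. Let $\A_f$ be the total ancestor potential of its tensor product with the Gromov--Witten theory of $X$.

The state space is $H\otimes H_N$. We write its points as $t=(h,y)$, where $h\in\one\otimes H_N=\T$ and $y\in H^{>0}\otimes H_N$. The Frobenius structure is conformal \cite{Ka} and is defined over $\O=\C[h][[y,Q]]$. Its grading operator is $\mu\otimes1+1\otimes\mu_N$, where $\mu_N$ has eigenvalues $\frac{i}{N+1}-\frac12$, $1\leq i\leq N$. At $t=f$ the operator $E\bullet$ is $(c_1\bullet)\otimes1+1\otimes U_f$, where $U_f$ is multiplication by $f$ in $\C[x]/(\pd_xf)$. Hence $E\bullet$ is invertible over $\O^\circ=\C[h,\Disc^{-1}][[y,Q]]$.

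We keep the value of $m$. The new operator $\theta$ again has no integer eigenvalues, so the definitions of Section \ref{formulation} apply. Sections \ref{sec:per}--\ref{sec:cor} use the same notation for all $N$. The case $N=1$ is $X$ itself.

We recall some standard facts \cite{G1,G3}. Up to a constant factor, $\widehat S_f^{-1}\A_f$ is independent of $f$. The series $\A_f$ does not change when a constant is added to $f$. Let $\L$ be the graph of the differential of the genus-$0$ part of $\log\A_f$. It contains the points $\bj(t)=-zS_fS_t^{-1}\one$, and its tangent spaces are the subspaces $S_fS_t^{-1}\H_+$, where $\H_+$ is the space of polynomials in $z$.

\subsection{Free fields.}\label{sec:per}
Put $\kappa=\theta^*+1=1-m-\theta$ and $\ell_t=E\bullet_t+z(\kappa+z\pd_z)$. Equations \eqref{periods} become
\begin{equation}\label{weyl}
\pd_aJ(\bg;t)=-J(z^{-1}v_a\bullet\bg;t),\qquad J(\ell_t\bg;t)=0.
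\end{equation}
The first equation shows that $J(S_t\bg;t-\gl\one)$ is independent of $t$. By homogeneity of the Frobenius structure, so is $S_t^{-1}\ell_tS_t$. The second equation gives $J(\ell_f\bg;f-\gl)=\gl J(\bg;f-\gl)$, and also
\begin{equation}\label{lower}
J(z^{k+1}v;t)=-J\bigl(z^kE\bullet(\kappa+k)^{-1}v;t\bigr).
\end{equation}
Thus every $I^{(n)}$ is obtained from $I^{(0)}$ by an invertible matrix over $\O^\circ$. The form on $\h^*$ dual to $(\ |\ )$ satisfies
\begin{equation}\label{dual}
\langle J(v;t),J(z^mw;t)\rangle=-(v,\theta^{-1}w).
\end{equation}

The currents acting on $\A_f$ are the quantizations of $\bg\mapsto J_\ga(\bg;f-\gl)$. Conjugation by $\widehat S_f$ identifies them with the currents acting on the descendant potential. Write $I^{(n)}(\gl)$ for $I^{(n)}(f-\gl)$. The contraction of two currents is $\hbar$ times
\[
B_{\ga\ga'}(\gl,\gl')=\sum_{k\geq0}(-1)^{k+1}\bigl(I_\ga^{(k+1)}(\gl),I_{\ga'}^{(-k)}(\gl')\bigr).
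\]
This is the propagator of \cite{BM2,M}.

\begin{lemma}\label{contraction}
We have
\[
B_{\ga\ga'}(\gl,\gl')=-\pd_{\gl'}^m\,\frac{\bigl(\theta I_\ga^{(0)}(\gl),I_{\ga'}^{(-m)}(\gl')\bigr)}{\gl-\gl'}
\]
in any formal expansion in which the terms of the sum tend to $0$. The right-hand side is symmetric under $(\ga,\gl)\leftrightarrow(\ga',\gl')$, and its pole on the diagonal is the one in \eqref{ope}.
\end{lemma}
\begin{proof}
Put $a_k=((\theta-k)I_\ga^{(k)}(\gl),I_{\ga'}^{(-m-k)}(\gl'))$. From \eqref{periods} and $\theta+\theta^*=-m$ we get
\[
(\gl-\gl')\bigl(I_\ga^{(k+1)}(\gl),I_{\ga'}^{(-m-k)}(\gl')\bigr)=a_k+a_{k+1}.
\]
Take the alternating sum over $k\geq0$ and apply $\pd_{\gl'}^m$. Summing over $k<0$ instead shows that $B_{\ga'\ga}(\gl',\gl)$ is given by the same expression. On the diagonal $a_0=-(\ga|\ga')$, which gives the pole.
\end{proof}

\subsection{The Lagrangian cone as a space of curves.}
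Consider curves $t(\gl)=f-\gl+c(\gl)$, where $c(\gl)=\sum c_k\gl^k$ and the $c_k$ are formal variables. The next lemma is the genus-$0$ form of the constraints.

\begin{lemma}\label{cone}
The equation $J(\bg;f-\gl)=\Pi(t(\gl))$ defines a formal isomorphism between such curves and the points $\bg\in\L$ near $-z\one$.
\end{lemma}
\begin{proof}
We have $J(\bj(t);f-\gl)=\Pi(t-\gl\one)$. Put
\[
\bj_c=\exp\Bigl(\sum_{k\geq1}\sum_ac^a_k\,\ell_f^k\,\pd_a\Bigr)\bj(t)\Big|_{t=f+c_0}.
\]
Since $\ell_f$ acts as multiplication by $\gl$, Taylor's formula gives $J(\bj_c;f-\gl)=\Pi(t(\gl))$. The operator $\ell_f$ preserves every tangent space $S_fS_t^{-1}\H_+$, because $\ell_t$ preserves $\H_+$. So the flows $\pd\bj/\pd c_k^a=\ell_f^k\pd_a\bj$ are tangent to the space of maps into $\L$, and $\bj_c\in\L$. (Compare \cite{CCIT} for this way of moving along the cone.) The linear part of $c\mapsto\bj_c$ is $c\mapsto\sum\ell_f^kc_k\in\H_+$. It is triangular, with invertible diagonal terms $(\kappa+k-1)\cdots(\kappa+1)\kappa$.
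\end{proof}

From now on we regard functions of $\bt$ as functions of the curve.

\subsection{Correlators.}\label{sec:cor}
The field $F(\gl)$ can be defined for any
\[
F\in\O^\circ[[t'+\one,t'',\dots]][[\hbar]]
\]
that involves finitely many derivatives modulo each power of $(Q,\hbar)$. We expand at the line $t=f-\gl$. Put $\langle F(\gl)\rangle_f=\A_f^{-1}F(\gl)\A_f$.

\begin{lemma}\label{expectation}
There is an operator $\E=1+O(\hbar)$ such that
\[
\langle F(\gl)\rangle_f=(\E F)(t(\gl),t'(\gl),\dots).
\]
Modulo each power of $\hbar$, it is a differential operator of finite order with coefficients in $\O^\circ[[t'+\one,t'',\dots]]$.
\end{lemma}
\begin{proof}
By Wick's formula, $\langle F(\gl)\rangle_f$ is the value on the line of $\exp(\sum_nC_n\cdot\pd^n/n!)F$. Here $\pd$ stands for the partial derivatives in the periods and their jets. The $C_n$ are the connected correlators of $J_\ga(\gl)-\Pi_\ga(f-\gl)$ and their derivatives, with the pole removed from $C_2$. We have $C_n=O(\hbar^{n-1})$. By Lemma \ref{cone}, the $\hbar^0$-term of $C_1$ moves the line to the curve $t(\gl)$. By \eqref{lower} and Lemma \ref{contraction} the period matrices cancel, so all coefficients lie in $\C[f,\gl,\Disc(f-\gl)^{-1}]$.

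Conjugation by $\widehat S_f$ shows that the correlator depends on the curve and not on the base point $f$. Since $\A_{f-\gl}=\A_f$, the correlator is unchanged when the curve and $\gl$ are translated together. It is therefore a function of the jet of the curve at $\gl$.
\end{proof}

We also need a local version at a point $f$ of the discriminant. Put
\[
\O_f=\C[[h-f,y,Q]],\qquad \O_f^\circ=\C[[h-f]][\Disc^{-1}][[y,Q]].
\]
Lemma \ref{expectation} applies to $F$ with coefficients in $\O_f^\circ$, and the correlators then have coefficients in $\C((\gl))$. A series with coefficients in $\O_f$ (globally, in $\O$) is called \emph{regular}. We call $F$ a \emph{constraint at $f$} if $\E F$ is regular. The jets of $c$ at $\gl$ are independent variables and $\Disc(f-\gl)$ is monic up to sign. So $F$ is a constraint at $f$ exactly when $\langle F(\gl)\rangle_f$ has no negative powers of $\gl$. For $N=1$ this is the definition in Section \ref{formulation}.

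\begin{lemma}\label{products}
If $F$ and $G$ are constraints at $f$, then so are $G'$ and all the vertex algebra products $F_{(n)}G$.
\end{lemma}
\begin{proof}
The statement for $G'$ is clear. The correlator $\langle F(\gl_1)G(\gl_2)\rangle_f$ has coefficients in $\C[[\gl_1,\gl_2]]$, localized at $\gl_1$, $\gl_2$ and $\gl_1-\gl_2$. Its Laurent coefficients on the diagonal are the $\langle (F_{(n)}G)(\gl_2)\rangle_f$. So it is enough to exclude poles along $\gl_2=0$ and $\gl_1=0$. By the symmetry in Lemma \ref{contraction}, we need only treat $\gl_2=0$.

Consider $\langle J(\nu_1)\cdots J(\nu_k)G(\gl_2)\rangle_f$. Apart from the period matrices at the $\nu_i$, it is rational in the $\nu_i$. Its expansion at $\nu_i=\infty$ is obtained by applying operators independent of $\gl_2$ to $G(\gl_2)\A_f$. Hence it has no pole along $\gl_2=0$. The field $F(\gl_1)$ is built from these products by subtracting contractions, differentiating, setting $\nu_i=\gl_1$, and multiplying by functions of $\gl_1$. None of these operations creates such a pole.
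\end{proof}

Suppose that $w_i$ are formal coordinates centered at $f$, and that $\widehat w_i\equiv w_i\pmod\hbar$ are constraints at $f$. Let $G$ be a regular differential polynomial. Define $\widehat G$ by replacing each monomial in the $w_i$ and their derivatives by the right-nested $(-1)$-st product of the $\widehat w_i$ and their derivatives, taken in a fixed order. Modulo $\hbar^{g+1}$, at most $3g$ factors of a monomial are changed. Hence the resulting series converges with bounded denominators, and $\E$ can be applied term by term. By Lemma \ref{products},
\begin{equation}\label{hat}
\widehat G\ \text{ is a constraint at $f$, and }\ \widehat G\equiv G\pmod\hbar.
\end{equation}

\subsection{Constraints with denominators.}
Now let $N=1$. The operator $\E$ preserves two gradings. The first is
\begin{equation}\label{grading}
\deg\pd_\gl^kt^a=1-|a|-k,\qquad \deg Q^\beta=\int_\beta c_1(X),\qquad\deg\hbar=3-d.
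\end{equation}
This is the dimension axiom. In the correlators it corresponds to $\deg\gl=1$ and $\deg\bt_k^a=1-|a|-k$.

The second is the \emph{differential degree}, in which $\pd_\gl^kt^a$ has degree $k$ and $\hbar$ has degree $-(m+1)$. Indeed, by \eqref{weyl} the rescaling of $\gl$ acts on $\H$ by
\[
\ell z^{-1}=\Bigl(z\pd_z+\tfrac12-\mu+z^{-1}E\bullet\Bigr)-\tfrac{m+1}2 .
\]
The operator in parentheses is the Virasoro operator $L_0$, whose constraint follows from the dimension and divisor axioms \cite{Ge}. By the dilaton equation, the scalar is compensated by rescaling $\hbar$.

Let $\V'$ be defined like $\V$, with the inverse of $(t^0)'$ adjoined before completing in $Q$.

\begin{lemma}\label{rational}
Theorem \ref{t1} holds with $\V'$ in place of $\V$. Moreover, $W^a$ is homogeneous for \eqref{grading}.
\end{lemma}
\begin{proof}
Since $\E=1+O(\hbar)$, we are forced to take for $-W_g^a$ the polar part in $t^0$ of the coefficient of $\hbar^g$ in $\E(t^a+\sum_{j<g}\hbar^jW^a_j)$. This series is homogeneous for both gradings. Its variables are $(t^0)^{-1}$, the $t^b$ with $b\neq0$, and the jets. All of them have negative degree for \eqref{grading}, with three exceptions: the odd variables $t^b$ with $|b|=\frac12$, the $t^b$ with $|b|=1$, and $(t^0)'+1$. So each coefficient of $Q^\beta$ is a polynomial in all the variables other than the $t^b$ with $|b|=1$ and $(t^0)'+1$. Homogeneity for the differential degree then shows that it is a Laurent polynomial in $(t^0)'$.
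\end{proof}

\medskip
\noindent{\em Proof of Theorem \ref{t2}, assuming Theorem \ref{t1}.}
By Lemma \ref{products}, $\W_X$ is a subalgebra. Apply \eqref{hat} with $\widehat t^a=W^a$. This gives a map $\V_+[[\hbar]]\to\W_X$ which is the identity modulo $\hbar$. The lowest term in $\hbar$ of any constraint lies in $\V_+$, because $\E=1+O(\hbar)$. So the map is bijective, which proves a).

For $m=1$, \eqref{periods} gives $(\ga|\ga')=-(E\bullet I_\ga^{(0)},I_{\ga'}^{(0)})$. Up to sign this is the intersection form evaluated on $d\Pi_\ga$ and $d\Pi_{\ga'}$. The bracket \eqref{ope} is constant in the coordinates $\Pi_\ga$, and b) follows.

For c), give $\bt$ and $\hbar\,\pd/\pd\bt$ order $1$, and $\hbar$ order $2$. Acting on $\A_X$, the terms of order $1$ in $W^a(\gl)$ are the components of $(d\Pi)^{-1}(J(\gl)-\Pi(-\gl\one))$. By \eqref{lower}, the multiplication part of this expression is polynomial in $\gl$. The coefficient of $\gl^{-k-1}$ is a combination of the $\hbar\,\pd/\pd\bt_j$ with $j\leq k$, and the term with $j=k$ has an invertible matrix. The constraints can therefore be rewritten as
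\[
\hbar\,\frac{\pd\A_X}{\pd\bt_k^a}=(\text{an operator with all terms of order}\geq2)\,\A_X .
\]
Dividing by $\A_X$ and comparing terms of equal order gives the recursion in $2g+n$.\qed

\section{The product with an $A_N$-singularity}\label{sec3}

We now compare the constraints of $X$ and of $X\otimes A_N$ near a generic point of the discriminant. Objects belonging to $X\otimes A_N$ carry a tilde where confusion is possible.

\subsection{Givental's formula for the product.}
Call $f\in\T$ \emph{good} if it has $N$ distinct critical values and one of them is $0$. Let $x_1,\dots,x_N$ be the critical points, with $f(x_1)=0$. Put $\Delta_i=\pd_x^2f(x_i)$ and $\Delta=\Delta_1$. Let $u(h)$ be the critical value that vanishes at $h=f$. Near $f$, the function $\Disc$ is $u$ times a unit.

By Teleman's theorem \cite{Te,PPZ}, the shifted Witten class at $f$ is Givental's graph sum for the $R$-matrix of $\T$. Multiply this identity by the Gromov--Witten classes of $X$, and use their splitting and unit axioms. We obtain
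\begin{equation}\label{givental}
\A_f=\widehat\Psi\widehat R\ \prod_{i=1}^N\A_X\bigl(\Delta_i\hbar;\sqrt{\Delta_i}\,\mathbf q^i\bigr),
\end{equation}
where $\Psi$ is the normalized canonical frame, and $\Psi$ and $R$ act on $H_N$ only.

Let $\cS$ be $\sqrt\Delta$ times the first component of $(\Psi R)^{-1}$. It is linear over $H$ and $z$, and by \cite{G2} it is the stationary phase expansion at $x_1$:
\[
\cS(\zeta)=\sqrt{\frac{\Delta}{2\pi z}}\int e^{-f(x)/z}\,\zeta(x)\,dx\in H[[z]].
\]
The differential equation for $R$ gives $\cS\,\wt\ell_f=\ell_0\,\cS$, where $\ell_0$ is the operator $\ell_t$ of $X$ at $t=0$. So for each $\ga\in\h$ the formula
\begin{equation}\label{van}
\wt J_\ga(\bg;f-\gl)=J_\ga(\cS\bg;-\gl\one)
\end{equation}
defines a period of $X\otimes A_N$ near $f$. It converges $\gl$-adically by \eqref{lower}. Since $R$ is symplectic, conjugation by $\widehat\Psi\widehat R$ turns the current $\wt J_\ga(\gl)$ into the current $J_\ga(\gl)$ acting on the first factor of \eqref{givental}. Comparing the poles in Lemma \ref{contraction}, we see that the pairing of the periods \eqref{van} is $\Delta\,(\ga|\ga')$.

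\subsection{Splitting of the period map.}

\begin{lemma}\label{split}
The module of periods near $f$ is an orthogonal sum $\h\oplus\h_{\rm inv}$, where $\h$ is embedded by \eqref{van} and the periods in $\h_{\rm inv}$ are regular.
\end{lemma}
\begin{proof}
On the line $f-\gl$, look for a solution $I^{(0)}=\sum_{n\geq0}I_n\gl^n$. The equation is $(n-\wt\theta)I_n=(n+1)E\bullet I_{n+1}$. Split each $I_n$ into its component in $H\otimes\ker U_f$ and the rest. The operator $\mu_N$ is skew-symmetric, so its diagonal entries in the canonical frame vanish. Hence the first diagonal block of $n-\wt\theta$ is $n-\theta$, which is invertible.

If we omit $c_1\bullet$ from $E\bullet$, the equations determine all the $I_n$ from the second component of $I_0$. The omitted term does not affect this conclusion, because modulo $Q$ it raises the cohomological degree, while the other operators preserve it. We obtain $(N-1)\dim H$ independent solutions. By \eqref{periods}, all their $I^{(n)}$ and all derivatives in $t$ are regular.

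The periods \eqref{van} are independent, and have coefficients in $\gl^{1/2}\C((\gl))[\log\gl]$. So they span a complement. Their pairing with a regular period is a constant of the same form, hence zero.
\end{proof}

Modulo $Q$, the genus-$0$ theory of $X\otimes A_N$ is that of $A_N$ with coefficients in the algebra $H$. Its points are then polynomials $F(x)$ with coefficients in $H$, and so are its tangent vectors $\zeta(x)$. For $F$ near $f$, let $u(F)\in H$ be the critical value near $x_1$, and put
\[
\cS_F(\zeta)=\sqrt{\frac{\Delta}{2\pi z}}\int e^{-(F(x)-u(F))/z}\,\zeta(x)\,dx\in H[[z]].
\]
The constant $\Delta$ is kept fixed. The oscillating integrals solve the quantum differential equation, so \eqref{weyl} and \eqref{van} give
\begin{equation}\label{classical}
\wt J_\ga(z^k\zeta;F)=J_\ga\bigl(z^k\cS_F(\zeta);u(F)\bigr)\pmod Q.
\end{equation}

\begin{lemma}\label{phi}
There is a map $\Phi\in H\otimes\O_f$ such that $\wt\Pi_\ga=\Pi_\ga\circ\Phi$ for all $\ga\in\h$. Modulo $Q$, the component $\Phi^0$ depends only on $h$ and is $u$ times a unit, and $\Phi^a(f)=0$ for $|a|=1$. The components of $\Phi$, together with the $\wt\Pi_\gamma$ for $\gamma$ in a basis of $\h_{\rm inv}$, are formal coordinates at $f$.
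\end{lemma}
\begin{proof}
By the genus-$0$ part of \eqref{givental}, the point $\cS\,\wt\bj(t)$ lies on the cone of $X$. At $t=f$ its coordinate is $\bt=z(\one-\cS(1))\in z^2\C[[z]]\one$. The variables $\bt_k$ with $k\geq2$ have negative degree. By homogeneity, we may therefore substitute this point into Lemma \ref{cone}, and the resulting curve is a power series in $\gl$. Let $\Phi(t)$ be its value at $\gl=0$. The whole curve is $\Phi(t-\gl\one)$, and \eqref{van} gives $\wt\Pi_\ga=\Pi_\ga\circ\Phi$. Homogeneity also gives $\Phi^a(f)=0$ modulo $Q$ for $|a|=1$.

For the rest of the proof set $Q=0$. Let $\kappa_0\neq0$ be the eigenvalue of $\kappa$ on $\one$, and let $g^0_k$ be the $\one$-component of $g_k$. Then
\[
J(\bg;t)=\sum_kg_k^0\,\frac{(-t^0)^{\kappa_0+k-1}}{\Gamma(\kappa_0+k)}
\]
is a period of $X$. Substituting it into \eqref{classical}, we find that $(-\Phi^0)^{\kappa_0}$ is $(-u)^{\kappa_0}$ times a series in $h-f$ with constant term $1$.

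Finally, compare determinants on the line $f-\gl$, separately on the even and odd parts. Terms that raise the cohomological degree do not contribute to traces. So $\pd_\gl\log\det d\wt\Pi=\tr\,(\gl-E\bullet_f)^{-1}\wt\theta$ has a simple pole with residue $\tr\theta$. In the same way, $\det d\Pi=\mathrm{const}\cdot(-t^0)^{\tr\theta}$. The quotient of $\det d\wt\Pi$ by $(\det d\Pi)\circ\Phi$ is the Jacobian of the proposed coordinates. Its logarithmic derivative is regular, so it is a unit.
\end{proof}

We write $\pd t/\pd\Phi$ for the derivative taken with the $\wt\Pi_\gamma$ fixed. For a tangent vector $\zeta$, define $\xi_\zeta\in H$ by
\begin{equation}\label{xi}
J_\ga(z^m\xi_\zeta;\Phi(t))=\wt J_\ga(z^m\zeta;t),\qquad\ga\in\h.
\end{equation}
Lemma \ref{split} and \eqref{dual} give
\begin{equation}\label{test}
(v,\theta^{-1}\xi_\zeta)=\Delta\,\Bigl(\frac{\pd t}{\pd\Phi}v,\ \wt\theta^{-1}\zeta\Bigr),\qquad v\in H.
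\end{equation}
In particular, $\xi_\zeta$ is regular.

\subsection{Transport of constraints.}
Let $\Phi^*$ denote the substitution of $\Phi,\Phi',\dots$ for $t,t',\dots$, together with $\hbar\mapsto\Delta\hbar$.

\begin{lemma}\label{transport}
The elements $\Phi^*W^a$, and $\wt\Pi_\gamma$ for $\gamma\in\h_{\rm inv}$, are constraints at $f$.
\end{lemma}
\begin{proof}
For $\wt\Pi_\gamma$ this is clear, since all coefficients of the current $\wt J_\gamma(\gl)$ are regular. We claim that $(\Phi^*W^a)(\gl)\A_f$ is obtained from the right-hand side of \eqref{givental} by applying $W^a(\gl)$ to the first factor. Since $W^a(\gl)\A_X$ has no negative powers of $\gl$, this proves the lemma.

Conjugation by $\widehat\Psi\widehat R$ identifies the currents involved. It also identifies their normally ordered products, which are defined by subtracting only the pole on the diagonal. Thus the two operators in the claim are Taylor expansions of one function of the same currents, centered at $\Pi(\Phi(f-\gl))$ and at $\Pi(-\gl\one)$.

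It remains to justify the rearrangement of these series. Fix a coefficient of $\gl^nQ^\beta\hbar^g$ and a monomial in the times of $X\otimes A_N$. In the graph sum for $\widehat R$, this bounds the valence of the vertex carrying $W^a$, apart from the dilaton leaves. Those leaves insert variables $\bt_k$ with $k\geq2$, which have negative degree. Each Taylor term of $W^a(\gl)$ is homogeneous of the same degree for \eqref{grading}, so the number of these leaves is bounded too. Only finitely many terms contribute, and the claim follows.
\end{proof}

\section{Proof of Theorem \ref{t1}}

By Lemma \ref{rational}, we must show that no $W_g^a$ contains a negative power of $(t^0)'$. Suppose otherwise. Choose the least $g$ for which this fails, and then a class $\beta$ of least degree, with respect to an ample divisor, for which it fails at $Q^\beta$. Let $P=(P^a)$ be the coefficient of $Q^\beta$ in $(W_g^a)$. It has differential degree $(m+1)g$, involves finitely many derivatives, and has poles of finite order in $t^0$ and $(t^0)'$.

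We work modulo $\hbar^{g+1}$ and modulo all $Q^{\beta'}$ with $\beta'\neq\beta$ and $\deg\beta'\geq\deg\beta$. Then
\begin{equation}\label{first}
W^a=W^a_{\rm pol}+\hbar^gQ^\beta P^a,
\end{equation}
where $W^a_{\rm pol}$ is a differential polynomial, and $\hbar^gQ^\beta$ is annihilated by $\hbar$ and by all $Q^{\beta'}$ with $\beta'\neq0$. We reach a contradiction in three steps.

\subsection{From $X$ to $X\otimes A_N$.}\label{step1}
In this step a differential polynomial has coefficients in $\O^\circ$, or locally in $\O_f^\circ$.

At a good point $f$, apply \eqref{hat} to the coordinates of Lemma \ref{phi}, centered at $f$, and the constraints of Lemma \ref{transport}. Let $\widehat G_{\rm pol}$ be the result of the same construction with $W_{\rm pol}^a$ in place of $W^a$. It is a differential polynomial. The $(-1)$-st product is the ordinary product modulo $\hbar$, so \eqref{first} gives
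\begin{equation}\label{derivation}
\widehat G=\widehat G_{\rm pol}+\hbar^gQ^\beta\Delta^g\sum_{a,k}\frac{\pd G}{\pd(\pd_\gl^k\Phi^a)}\,\pd_\gl^k\,\Phi^*P^a .
\end{equation}

Fix a flat coordinate $t^A$ of $X\otimes A_N$. We claim that for $1\leq j\leq g$ there is a global differential polynomial $\wt W^A$ such that, at every good point,
\[
\wt W^A=\widehat G_{\rm pol}+\hbar^jZ .
\]
Here $G$ and $Z$ are local differential polynomials, $G$ is regular, and $G\equiv t^A\pmod\hbar$.

For $j=1$ take $\wt W^A=t^A$. Suppose that the claim holds for some $j<g$. By \eqref{hat} and \eqref{derivation}, $\E\wt W^A\equiv\hbar^jZ$ modulo $\hbar^{j+1}$ and regular terms. Expand the coefficient of $\hbar^j$ in $\E\wt W^A$ in the variables $t'+\one,t'',\dots$. All but finitely many of its coefficients are regular at one good point. They are then regular everywhere, because the discriminant is irreducible. Subtract the finitely many other terms, times $\hbar^j$, from $\wt W^A$. Now $Z$ is regular modulo $\hbar$ at every good point, so it can be absorbed into $G$. This proves the claim.

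Take $j=g$, and let $-\wt P^A$ be the coefficient of $\hbar^gQ^\beta$ in $\E\wt W^A$. It is a global series, whose coefficients have poles only along the discriminant. By \eqref{derivation}, at every good point
\begin{equation}\label{local}
\wt P\equiv\Delta^g\,\frac{\pd t}{\pd\Phi}\,\Phi^*P+(\text{a differential polynomial})
\end{equation}
modulo regular terms. Only the reduction of $\Phi$ modulo $Q$ enters this formula, so from now on $Q=0$.

By Lemma \ref{phi}, $\Phi^0=\epsilon u$ with $\epsilon$ a unit, and so $(\Phi^0)'=\epsilon u'+\epsilon'u$. The pole of $\Phi^*P$ in $u$ has finite order. We can therefore expand $1/(\Phi^0)'$ in powers of $u$ and drop the regular terms. In this way the right-hand side of \eqref{local} becomes an element of $(\O_f^\circ/\O_f)[t',t'',\dots][1/u']$.

Let $D=\prod_iu_i'$ be the product of the derivatives of all the critical values of $h$. It is a polynomial in $h$ and $h'$. For large $M$, the series $D^M\wt P$ is a differential polynomial modulo regular terms at a good point. By irreducibility again, there is a global differential polynomial $K$ with
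\begin{equation}\label{global}
D^M\wt P\equiv K\quad\text{modulo regular terms.}
\end{equation}
At every good point, $K$ is then congruent to $D^M$ times the right-hand side of \eqref{local}. This is an identity between polynomials in the jets, so it can be evaluated on curves with arbitrary derivatives.

\subsection{Curves tangent to the discriminant.}\label{step2}
Fix $L\geq2$, and let $N>L+1$ be even. Consider the following family of curves, with parameter $\gl$:
\begin{equation}\label{family}
F(x,\gl)=e\,x^{N+1}+sx^2+\gl x+\delta+\sum_{0\leq i\leq j\leq L}b_{ij}\gl^ix^j,\qquad e=\frac1{N+1}.
\end{equation}
Here $s$ and $\delta$ are scalars and the $b_{ij}\in H$ are formal parameters. We work over the quotient $B$ of $\C[[b]]$ by a power of its maximal ideal. The formula relating flat coordinates to coefficients is applied in the algebra $H$. Call
\[
\zeta=\gl^ix^jv_a,\qquad 0\leq i\leq j<N,
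\]
an \emph{admissible} tangent vector. Its flat components are polynomials in $s,\delta,\gl,b$.

At $b=0$ we have $u_i'=x_i$ and $\pd_xF=x^N+2sx+\gl$. Hence
\[
D=\gl,\qquad \Disc|_{\gl=0}=\delta\,(\delta^{N-1}+cs^{N+1})\quad\text{with }c\neq0.
\]
Since $N$ is even, the points of the discriminant with $\gl=0$ and $s\neq0$ are good. Expanding $1/\Disc$ in powers of $\gl$, put
\[
\R_\zeta(\delta,s)=\Res_{\gl=0}\ \frac{(K,\wt\theta^{-1}\zeta)}{D^M}\,d\gl .
\]
This is a rational function with coefficients in $B$, and its denominator is a power of $\delta(\delta^{N-1}+cs^{N+1})$.

At a zero of the second factor with $s\neq0$, the critical point with critical value $0$ is not $x=0$. So $u'$ is a unit there, and the right-hand side of \eqref{local} has no pole at $\gl=0$. The regular terms in \eqref{global} contribute a regular function of $\delta$. Hence $\R_\zeta$ has no pole along the second factor, and
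\begin{equation}\label{poly}
\R_\zeta\in B[s,\delta,\delta^{-1}].
\end{equation}

At $\delta=0$ and $s\neq0$ we have $\Delta=2s$. In $B[[\delta,\gl]]$, modulo nilpotents, $u=\delta-\gl^2/4s+\cdots$ and $u'$ is $\gl$ times a unit. The coefficient of $\delta^{-k-1}$ in $\R_\zeta$, for $k\geq0$, is therefore a Grothendieck residue with respect to $(u,u')$. The differential polynomial in \eqref{local} does not contribute to it. By the transformation law for residues and \eqref{test}, this coefficient equals, up to a fixed sign,
\begin{equation}\label{residue}
\R_{\zeta,k}=(2s)^{g-1}\Res\ \delta^k\,\bigl(\Phi^*P,\theta^{-1}\xi_\zeta\bigr)\,d\delta\,d\gl ,
\end{equation}
where the residue is taken with respect to $(\Phi^0,(\Phi^0)')$. By \eqref{poly}, \emph{$\R_{\zeta,k}$ is a polynomial in $s$.}

\subsection{Vanishing of the residues.}\label{step3}
By \eqref{classical} and \eqref{xi}, the series $\Phi$ and $\xi_\zeta$ are determined by
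\begin{equation}\label{determine}
\Pi(\Phi)=J\bigl(-z\cS_F(1);u(F)\bigr),\qquad
J(z^m\xi_\zeta;\Phi)=J\bigl(z^m\cS_F(\zeta);u(F)\bigr).
\end{equation}
These equations make sense for any value of $e$ in \eqref{family}, and the coefficients of their solutions lie in $B[s^{\pm1},e]$. Substitute $(x,\gl)\mapsto(\sigma x,\gl/\sigma)$ in $F$. This multiplies $s$, $e$ and $b_{ij}$ by $\sigma^2$, $\sigma^{N+1}$ and $\sigma^{j-i}$ respectively. The factor $\sqrt{2s}\,dx$ in $\cS_F$ is invariant. Therefore $\Phi(\gl)$ is replaced by $\Phi(\gl/\sigma)$, and $\xi_\zeta(\gl)$ by $\sigma^{i-j}\xi_\zeta(\gl/\sigma)$ for $\zeta=\gl^ix^jv_a$. In particular, $\Phi$ and $\xi_\zeta$ are regular for all $e\neq0$, and hence for all $e$.

Modulo nilpotents, the Jacobian of $(\Phi^0,(\Phi^0)')$ at $\delta=\gl=0$ is $-1/2s$. So \eqref{residue} defines an element $\R_{\zeta,k}\in B[s^{\pm1},e]$. It is homogeneous for the grading $\deg s=2$, $\deg e=N+1$, $\deg b_{ij}=j-i$, and its degree is
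\[
2(g-1)-(m+1)g+1-(j-i)=-1-(m-1)g-(j-i)<0 .
\]
All the variables have non-negative degree, so every monomial of $\R_{\zeta,k}$ contains a negative power of $s$. For a fixed monomial in $b$, different powers of $e$ come with different powers of $s$. But at $e=1/(N+1)$ we have a polynomial in $s$. Hence
\begin{equation}\label{vanish}
\R_{\zeta,k}=0\quad\text{identically in $s$ and $e$.}
\end{equation}

Now put $e=0$ and $s=1$. The integer $N$ disappears from \eqref{determine}, so \eqref{vanish} holds for all $L$, all $B$, all $k\geq0$, and all $\zeta=\gl^ix^jv_a$ with $i\leq j$. At $b=\delta=0$ we have $F=x^2+\gl x$ and $\Phi=u=-\gl^2/4$.

\begin{lemma}\label{span}
Let $b=\delta=0$, and fix an integer $r$. Define $\xi^{(r)}_\zeta\in H[\gl]$ by
\[
J(z^r\xi_\zeta^{(r)};u\one)=J(z^r\cS_F(\zeta);u\one).
\]
Then the vectors $\xi_\zeta^{(r)}$, for $\zeta=\gl^ix^jv_a$ with $i\leq j$, span $H[\gl]$.
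\end{lemma}
\begin{proof}
Write $(c)_l=c(c+1)\cdots(c+l-1)$. The Gaussian integral gives
\[
\cS_F(x^j)=\sum_l\binom j{2l}\Bigl(\frac12\Bigr)_l\Bigl(-\frac\gl2\Bigr)^{j-2l}z^l .
\]
Apply \eqref{lower} with $E\bullet=u+c_1\cup$. Let $c\in\frac12+\mathbb Z$ be the eigenvalue of $\kappa+r$ on $v_a$. Modulo classes of higher cohomological degree, $\xi^{(r)}_\zeta=\gl^i(-\gl/2)^j\,C_j\,v_a$, where
\[
C_j=\sum_l\binom j{2l}\frac{(1/2)_l}{(c)_l}
=\frac{\bigl(c-\frac12+\lceil j/2\rceil\bigr)_{\lfloor j/2\rfloor}}{(c)_{\lfloor j/2\rfloor}}
\]
by the Chu--Vandermonde identity. Thus $C_j=0$ exactly when $\lceil j/2\rceil\leq\frac12-c\leq j-1$. For any $n$, at least one of $C_n$ and $C_{\lceil n/2\rceil}$ is therefore non-zero. Both choices $j=n$ and $j=\lceil n/2\rceil$ satisfy $n-j\leq j$. So we obtain $\gl^nv_a$ modulo classes of higher degree, and the lemma follows by descending induction on the degree.
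\end{proof}

Let $n\geq1$ be at least the order of the highest derivative in $P$. At $b=\delta=0$, the derivative of $\Phi$ in the direction $\zeta$ is $\xi_\zeta^{(0)}$. By Lemma \ref{span}, for large $L$ the map
\[
(b,\delta,\gl)\longmapsto(\Phi,\Phi',\dots,\pd_\gl^n\Phi)
\]
is a formal submersion onto the neighborhood of the $n$-jet of $-\gl^2\one/4$ at $\gl=0$.

By assumption, $P$ has a non-zero term containing negative powers of both $t^0$ and $(t^0)'$. That is, its class in the local cohomology $H^2_{(t^0,(t^0)')}$ is non-zero. The coefficients of $P$ are polynomials in the jets, so the class stays non-zero in the completion at this jet. It also stays non-zero after pull-back by a submersion. The functions $b$, $\Phi^0$, $(\Phi^0)'$ are coordinates on the source. Hence, for $B$ large enough, $\Phi^*P$ defines a non-zero class in $H\otimes H^2_{(\delta,\gl)}(B[[\delta,\gl]])$.

On the other hand, $\xi_\zeta=\xi_\zeta^{(m)}$ at $b=\delta=0$. By Lemma \ref{span} and Nakayama's lemma, the vectors $\delta^k\xi_\zeta$ span a dense $B$-submodule of $H\otimes B[[\delta,\gl]]$. The residue pairing is non-degenerate, so some $\R_{\zeta,k}$ is non-zero. This contradicts \eqref{vanish}, and the proof of Theorem \ref{t1} is complete.\qed

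\begin{thebibliography}{ABDKS}
\bibitem[AM]{AM} M. Adler, P. van Moerbeke, \emph{A matrix integral solution to two-dimensional $W_p$-gravity}, Comm. Math. Phys. 147 (1992).
\bibitem[ABDKS]{ABDKS} A. Alexandrov, B. Bychkov, P. Dunin-Barkowski, M. Kazarian, S. Shadrin, \emph{A universal formula for the $x$--$y$ swap in topological recursion}, arXiv:2212.00320.
\bibitem[AKM]{AKM} T. Arakawa, T. Kuwabara, F. Malikov, \emph{Localization of affine W-algebras}, Comm. Math. Phys. 335 (2015).
\bibitem[BM1]{BM1} B. Bakalov, T. Milanov, \emph{$\W_{N+1}$-constraints for singularities of type $A_N$}, arXiv:0811.1965.
\bibitem[BM2]{BM2} B. Bakalov, T. Milanov, \emph{$\W$-constraints for the total descendant potential of a simple singularity}, Compos. Math. 149 (2013).
\bibitem[BLS]{BLS} X. Blot, D. Lewa\'nski, S. Shadrin, \emph{On the strong DR/DZ equivalence conjecture}, preprint (2024).
\bibitem[BPS]{BPS} A. Buryak, H. Posthuma, S. Shadrin, \emph{A polynomial bracket for the Dubrovin--Zhang hierarchies}, J. Differential Geom. 92 (2012).
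\bibitem[CCIT]{CCIT} T. Coates, A. Corti, H. Iritani, H.-H. Tseng, \emph{Computing genus-zero twisted Gromov--Witten invariants}, Duke Math. J. 147 (2009).
\bibitem[D]{D} B. Dubrovin, \emph{On almost duality for Frobenius manifolds}, arXiv:math/0307374.
\bibitem[DZ]{DZ} B. Dubrovin, Y. Zhang, \emph{Frobenius manifolds and Virasoro constraints}, Selecta Math. 5 (1999).
\bibitem[EHX]{EHX} T. Eguchi, K. Hori, C.-S. Xiong, \emph{Quantum cohomology and Virasoro algebra}, Phys. Lett. B 402 (1997).
\bibitem[EJX]{EJX} T. Eguchi, M. Jinzenji, C.-S. Xiong, \emph{Quantum cohomology and free field representation}, Nuclear Phys. B 510 (1998).
\bibitem[Ge]{Ge} E. Getzler, \emph{The Virasoro conjecture for Gromov--Witten invariants}, arXiv:math/9812026.
\bibitem[G1]{G1} A. Givental, \emph{Gromov--Witten invariants and quantization of quadratic Hamiltonians}, Mosc. Math. J. 1 (2001).
\bibitem[G2]{G2} A. Givental, \emph{$A_{n-1}$ singularities and $n$KdV hierarchies}, Mosc. Math. J. 3 (2003).
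\bibitem[G3]{G3} A. Givental, \emph{Symplectic geometry of Frobenius structures}, arXiv:math/0305409.
\bibitem[Ka]{Ka} R. Kaufmann, \emph{The tensor product in the theory of Frobenius manifolds}, Internat. J. Math. 10 (1999).
\bibitem[Ko]{Ko} M. Kontsevich, \emph{Intersection theory on the moduli space of curves and the matrix Airy function}, Comm. Math. Phys. 147 (1992).
\bibitem[LW]{LW} X. Liu, C. Wang, \emph{An AI-generated proof of Virasoro conjecture for Gromov--Witten invariants}, arXiv:2612.22837.
\bibitem[M]{M} T. Milanov, \emph{The Eynard--Orantin recursion for the total ancestor potential}, Duke Math. J. 163 (2014).
\bibitem[OP]{OP} A. Okounkov, R. Pandharipande, \emph{Virasoro constraints for target curves}, Invent. Math. 163 (2006).
\bibitem[PPZ]{PPZ} R. Pandharipande, A. Pixton, D. Zvonkine, \emph{Relations on $\overline{\mathcal M}_{g,n}$ via $3$-spin structures}, J. Amer. Math. Soc. 28 (2015).
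\bibitem[Te]{Te} C. Teleman, \emph{The structure of 2D semi-simple field theories}, Invent. Math. 188 (2012).
\bibitem[W]{W} E. Witten, \emph{Two-dimensional gravity and intersection theory on moduli space}, Surveys in Differential Geometry 1 (1991).
\end{thebibliography}

\end{document}
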